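\documentclass[a4paper, oneside]{amsart}

\usepackage{amsthm, amsmath, amssymb}
\usepackage[top=2cm, bottom=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{cor}{Corollary}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}

\title{Real projective structures on graph manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We assemble real projective 3-manifolds from circle bundles over cone surfaces. A cone point on one surface cancels against a cone point on the next when the cone angle on each side equals the fiber length on the other. By tuning the cone angles, we prove that every graph manifold has a finite cover with a real projective structure, and we give a numerical condition under which no cover is needed.

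We also show that $\RP^3 \# \RP^3$ is the only closed, orientable, geometric 3-manifold without a real projective structure.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and results}
Every closed surface has a real projective structure, because the three geometries of constant curvature have projective models. Moln\'ar and Thiel found projective models for Thurston's eight geometries, although the models for the two product geometries miss the isometries that reverse the line factor~\cite{Mol, Thi}. Cooper and Goldman showed that this defect matters: $\RP^3 \# \RP^3$ has no real projective structure~\cite{CG}. Deciding which closed 3-manifolds have one is an open problem, even for irreducible manifolds, and even up to finite covers.

For an irreducible manifold, the difficulty is to carry a structure across the tori of the JSJ decomposition. Benoist and Ballas--Danciger--Lee did this in many examples using convex structures~\cite{Ben, BDL}. However, Benoist also proved that the JSJ pieces of an indecomposable properly convex 3-manifold are all hyperbolic. We'll work at the other extreme, with \emph{graph manifolds}: the closed, orientable, irreducible 3-manifolds whose pieces are all Seifert fibered. Kapovich proved that a graph manifold has a finite cover with a flat \emph{conformal} structure, unless it's modeled on Nil or Sol~\cite{Kap93, Kap08}. In projective geometry, Schottky-type gluings along lines give particular examples, but to our knowledge the corresponding existence problem has been open. Our main result settles it.

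\begin{thmx}[Corollary~\ref{cor:virtual}]\label{intro:virtual}
Every graph manifold has a finite cover that admits a real projective structure.
\end{thmx}

The idea comes from Fenyes and Maret, who build hyperbolic cone spheres with prescribed holonomy by joining three-cornered spheres, called \emph{samosas}, at corners with complementary angles~\cite{FM}. Faraco and Maret join cone tori in the same way~\cite{FaM}. We borrow two features of this construction. Pieces are joined at cone points, which cancel in pairs, and the cone angle at a junction is a free parameter that controls the areas of the pieces. We apply both one dimension up, to circle bundles over cone surfaces. Over a cone point, there's a projective map that exchanges the circle around the point with the fiber (Section~\ref{sec:two-lines}). Two cone points are therefore complementary when the cone angle of each one is the fiber length of the other. Fenyes and Maret's slit gluing leaves a singularity of angle $4\pi$ behind. Since we can rescale the neck at a junction, our gluing needs no slit and leaves no singularity.

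The construction often works without passing to a cover. Consider a graph manifold with a \emph{splitting} into Seifert pieces $M_v$ over orientable bases (Definition~\ref{defn:splitting}). Let $g_v$ be the genus of the base of $M_v$, and let $n_v$ be the number of boundary tori plus the number of exceptional fibers. The \emph{charge} $k_v \in \Q$ is the Euler number of $M_v$ relative to the fibers of its neighbors (Section~\ref{sec:graph-review}).

\begin{thmx}[Theorem~\ref{thm:criterion}]\label{intro:criterion}
Suppose the pieces of a split graph manifold can be given signs $\varepsilon_v = \pm 1$, opposite on the two sides of each torus, so that every piece satisfies one of these conditions:
\begin{itemize}
\item[(a)] $\varepsilon_v k_v > 0$, and the piece has $g_v \ge 1$ or at least three exceptional fibers;
\item[(b)] $|k_v| + n_v < 2g_v - 4$.
\end{itemize}
Then the manifold admits a real projective structure.
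\end{thmx}

Condition~(a) puts no bound on the gluing data. For example, it applies to infinitely many non-geometric integer homology spheres (Corollary~\ref{cor:homology}). With a separate analytic argument, we also close the gap left by the projective models of Thurston's geometries in the orientable case.

\begin{thmx}[Corollary~\ref{cor:geometric}]\label{intro:geometric}
A closed, orientable, geometric 3-manifold admits a real projective structure if and only if it isn't $\RP^3 \# \RP^3$.
\end{thmx}

Several of our ingredients have well-known ancestors. When all the angles and lengths are $2\pi$, our gluing is a real form of the combination along lines used by Kato and Nori~\cite{Kat, Nor}. Luo built flat conformal structures on circle bundles by gluing along tori with elliptic holonomy~\cite{Luo}. Over closed surfaces without cone points, our two kinds of blocks become familiar projective circle bundles: see Guichard--Wienhard~\cite{GW08, GW12} and Alessandrini--Davalo--Li~\cite{ADL}. The proof of Theorem~\ref{intro:geometric} adapts the Higgs bundle method of Baraglia~\cite{Bar} and Collier--Tholozan--Toulisse~\cite{CTT}, who treat circle bundles over closed orientable surfaces. The ``only if'' part of that theorem is Cooper and Goldman's result.

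We don't decide whether every graph manifold is projective before passing to a cover. Section~\ref{sec:questions} describes what's missing.

\subsection{Structure of the paper}
Section~\ref{sec:background} collects the results we'll cite. In Section~\ref{sec:ends}, we introduce conical ends of projective manifolds and explain how to glue and fill them. We build the blocks in Section~\ref{sec:blocks}, and we assemble them in Section~\ref{sec:assembling} to prove Theorems~\ref{intro:criterion} and~\ref{intro:virtual}. The proof of Theorem~\ref{intro:geometric}, in Section~\ref{sec:geometric}, can be read on its own.

\section{Background}\label{sec:background}
\subsection{Review of projective structures}
A \emph{real projective structure} on a 3-manifold is an atlas of charts into $\RP^3$ whose transition maps are locally projective. Equivalently, it's given by a \emph{developing map}: a local diffeomorphism from the universal cover to $\RP^3$ which is equivariant with respect to a representation into $\operatorname{PGL}_4 \R$. We'll call a manifold \emph{projective} if it admits such a structure.

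\begin{thm}[\cite{Mol, Thi, CG}]\label{thm:models}
A closed 3-manifold modeled on one of the six non-product Thurston geometries is projective. So is a closed manifold modeled on $S^2 \times \R$ or $\HH \times \R$ whose deck group preserves the orientation of $\R$. The manifold $\RP^3 \# \RP^3$ is not projective.
\end{thm}

Here, and throughout the paper, $\HH$ is the hyperbolic plane.

\subsection{Review of cone surfaces}
\begin{defn}
A \emph{M\"obius cone surface} is a closed Riemann surface with finitely many marked points and a compatible $\CP^1$ structure on their complement. Around each marked point, there must be a centered holomorphic coordinate $\zeta$ in which the developing map is $\zeta^{\theta/2\pi}$, up to a M\"obius transformation. The number $\theta > 0$ is the \emph{cone angle}. Following~\cite{FM}, we call it \emph{whole} if it lies in $2\pi\Z$, and \emph{fractional} otherwise.
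\end{defn}

A hyperbolic, flat, or spherical cone metric makes an oriented surface into a M\"obius cone surface. In positive genus, these metrics realize every list of angles.

\begin{thm}[\cite{McO, Tro, MP}]\label{thm:cone-metrics}
Take $g \ge 1$ and $\theta_1, \ldots, \theta_n > 0$, and let $A = 2\pi(2g-2+n) - \sum_j \theta_j$. The closed oriented surface of genus $g$ has a constant-curvature cone metric with angles $\theta_1, \ldots, \theta_n$. The metric is hyperbolic with area $A$ if $A > 0$, flat if $A = 0$, and spherical if $A < 0$.
\end{thm}

The first two cases are due to McOwen and Troyanov, and the third to Mondello and Panov.

\subsection{Review of graph manifolds}\label{sec:graph-review}
\begin{defn}\label{defn:splitting}
A \emph{splitting} of an oriented graph manifold $M$ is a nonempty family of disjoint tori that cuts $M$ into Seifert fibered pieces $M_v$, with two properties. The base orbifold of each piece is orientable, with Euler characteristic $\chi_v < 0$. On each torus, the fibers from the two sides are not isotopic.
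\end{defn}

Removing fibered neighborhoods of the exceptional fibers from $M_v$ leaves a product $F_v \times S^1$, where $F_v$ is a compact surface of genus $g_v$ with $n_v$ boundary curves. Fix a product structure, and orient the factors so that they induce the orientation of $M$. Let $f_v$ be the class of the fiber, and let $s_1, \ldots, s_{n_v}$ be the oriented boundary curves of $F_v \times \{\mathrm{pt}\}$. Then $(s_j, f_v)$ is a positive basis for the homology of the $j$th torus, oriented as the boundary of $F_v \times S^1$.

Each of these tori has a distinguished primitive class
\[ m_j = p_j s_j + q_j f_v, \qquad p_j > 0. \]
If the torus surrounds an exceptional fiber, $m_j$ is the meridian of the solid torus we removed, and $p_j \ge 2$. If the torus is shared with a piece $M_w$, then $m_j = \pm f_w$. The Euler characteristic and the \emph{charge} of the piece are
\begin{equation}\label{eq:charge}
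\chi_v = \chi(F_v) + \sum_{j \text{ exceptional}} \frac{1}{p_j}, \qquad\qquad k_v = \sum_{j=1}^{n_v} \frac{q_j}{p_j}.
\end{equation}
Changing the product structure shifts the numbers $q_j/p_j$ by integers that sum to zero, and reversing the orientations of both factors leaves them alone. The charge therefore depends only on the splitting and the orientation of $M$. Up to sign, it's the standard invariant surveyed in~\cite{BS}.

\begin{thm}[{\cite[Lemma~2.1]{KL}}]\label{thm:product-cover}
Every non-geometric graph manifold has a finite cover with a splitting whose pieces are products $F_v \times S^1$, where each $F_v$ has genus at least two.
\end{thm}

\section{Gluing projective manifolds along conical ends}\label{sec:ends}
\subsection{The complement of two lines}\label{sec:two-lines}
Think of $\RP^3$ as $(\C^2 \smallsetminus 0)/\R^\times$, and write its points as $[z_1 : z_2]$. The equations $z_1 = 0$ and $z_2 = 0$ define two disjoint lines. The map
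\[ \Phi \colon \R^3 \to \RP^3, \qquad \Phi(t, x, y) = \big[ e^{-(t + ix + iy)/2} : e^{(t + ix - iy)/2} \big] \]
is the universal covering of their complement. Its coordinates are characterized by
\begin{equation}\label{eq:coordinates}
z_2/z_1 = e^{t + ix}, \qquad\qquad \arg(z_1 z_2) = -y.
\end{equation}
From now on, $\R^3$ carries the projective structure with developing map $\Phi$.

We'll call the two maps $(x, y) \mapsto \pm(y, -x)$ \emph{quarter turns}, and we'll call $(x, y) \mapsto (-x, y)$ the \emph{mirror}.

\begin{lem}\label{lem:symmetries}
The translations of $\R^3$ are projective. So is the map $(t, x, y) \mapsto (-t, \sigma(x, y))$, whenever $\sigma$ is a quarter turn or the mirror.
\end{lem}
\begin{proof}
Under $\Phi$, translations correspond to complex diagonal matrices. The map $(t, x, y) \mapsto (-t, y, -x)$ corresponds to the real-linear map $(z_1, z_2) \mapsto (z_2, \bar{z}_1)$, and the other quarter turn gives its inverse. The map $(t, x, y) \mapsto (-t, -x, y)$ corresponds to $(z_1, z_2) \mapsto (z_2, z_1)$.
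\end{proof}

\subsection{Conical ends}
Let $W$ be a compact 3-manifold, not necessarily connected, whose boundary is a union of tori. Suppose the interior of $W$ has a projective structure.

\begin{defn}\label{defn:end}
The structure has a \emph{conical end} at a boundary torus $T$ if a neighborhood of the corresponding end is projectively isomorphic to
\[ (-\infty, t_0) \times \R^2/\Lambda \]
for some lattice $\Lambda \subset \R^2$, with the sets $\{t < c\}$ forming a basis of neighborhoods of the end. The induced isomorphism $\Pi \colon H_1(T; \Z) \to \Lambda \subset \R^2$ is the \emph{period map}.
\end{defn}

We treat the projective isomorphism as part of the data. For very negative $c$, the torus $\{t = c\}$ is incompressible in a collar of $T$, so it's parallel to $T$~\cite{Wal}. Truncating the end at that torus therefore gives back $W$, up to diffeomorphism.

\begin{lem}[Gluing]\label{lem:gluing}
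Suppose $W$ has conical ends at two different tori $T$ and $T'$, with period maps $\Pi$ and $\Pi'$. Let $h \colon T \to T'$ be a diffeomorphism satisfying $\Pi' \circ h_* = \sigma \circ \Pi$, where $\sigma$ is a quarter turn or the mirror. Then the manifold obtained by gluing $T$ to $T'$ along $h$ has a projective structure on its interior, which agrees with the old one near the other boundary tori.
\end{lem}
\begin{proof}
Choose $c$ so negative that the regions $\{t \le c + 1\}$ of the two ends are defined and disjoint. Delete $\{t \le c - 1\}$ from both ends. By Lemma~\ref{lem:symmetries}, the map $(t, x, y) \mapsto (2c - t, \sigma(x, y))$ is projective. Since $\sigma$ takes one period lattice to the other, this map descends to a projective isomorphism between the two collars $\{c - 1 < t < c + 1\}$. It reverses $t$, so identifying the collars has the same effect as truncating both ends at $t = c$ and gluing the resulting tori along $\sigma$. This gluing acts on homology like $h$, so it's isotopic to $h$.
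\end{proof}

\begin{lem}[Filling]\label{lem:filling}
Suppose $W$ has a conical end at $T$, and a primitive class $m \in H_1(T; \Z)$ has period $(-2\pi, 2\pi)$. Then the structure extends over the Dehn filling of $W$ along $m$.
\end{lem}
\begin{proof}
Give $\C \times \R$ the projective structure with developing map $(\xi, \psi) \mapsto [e^{-i\psi/2} : \xi]$. The formulas
\[ \xi = e^{t + i(x - y)/2}, \qquad\qquad \psi = x + y \]
identify $\R^3/\Z(0, -2\pi, 2\pi)$ projectively with $\C^\times \times \R$. Complete $(-2\pi, 2\pi)$ to a basis of $\Lambda$ with a vector $(x_1, y_1)$. This vector acts projectively on all of $\C \times \R$, rotating $\xi$ and translating $\psi$ by $x_1 + y_1 \neq 0$. The quotient of $\{|\xi| < e^{t_0}\}$ by this action is an open solid torus with meridian $m$. The complement of its core is the given end.
\end{proof}

\section{Building projective circle bundles}\label{sec:blocks}
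\subsection{Overview}
Let $F$ be a compact, connected, oriented surface with boundary curves $s_1, \ldots, s_n$, where $n \ge 1$. As before, we see these curves in $F \times S^1$, and we write $f$ for the class of the fiber.

\begin{defn}\label{defn:block}
A \emph{block} over $F$ is a projective structure on the interior of $F \times S^1$ whose ends are all conical, with periods of the form
\[ \Pi(f) = (0, \ell), \qquad\qquad \Pi(s_j) = (-\theta_j, y_j). \]
The \emph{fiber length} $\ell \neq 0$ must be the same at every end, and the \emph{cone angles} $\theta_j$ must be positive. The numbers $y_j$ are the \emph{twists}, and the \emph{excess} of the block is
\[ E = 2\pi\chi(F) + \sum_j y_j. \]
\end{defn}

Fiber lengths are signed: reversing the $S^1$ factor changes the sign of $\ell$ and nothing else.

We'll need two kinds of blocks. A M\"obius cone surface gives blocks with any fiber length and zero excess. A hyperbolic cone surface gives blocks with fiber length $\pm 2\pi$ whose excess is twice its area, up to a sign we can choose.

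\subsection{Chains of samosas}
We start by making sure we have enough M\"obius cone surfaces.

\begin{lem}\label{lem:samosas}
There's a M\"obius cone surface of genus $g$ with prescribed cone angles as long as $g \ge 1$ or at least three of the angles are fractional.
\end{lem}
\begin{proof}
Theorem~\ref{thm:cone-metrics} covers positive genus, so suppose $g = 0$. Two M\"obius cone surfaces can be joined at cone points of the same angle $\theta$. To do this, remove a small disk around each point and identify the surrounding annuli through $\zeta\zeta' = \delta$, with $\delta > 0$ small. The two developing maps $\zeta^{\theta/2\pi}$ and $(\zeta')^{\theta/2\pi}$ then differ by a M\"obius transformation, and both cone points disappear.

For any three fractional angles $\theta_j$, take the hypergeometric equation with exponent differences $\theta_j/2\pi$. Its local solutions have no logarithmic terms, so the ratio of two independent solutions develops a M\"obius cone sphere with the given angles. This is the M\"obius version of a samosa. Joining $r - 2$ samosas in a chain, with any fractional angles at the junctions, we get a sphere with any list of $r \ge 3$ fractional angles.

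It remains to add whole angles $2\pi a_1, \ldots, 2\pi a_d$. Let $2\pi c$ be one of the prescribed fractional angles, let $S = \sum_i (a_i - 1)$, and choose distinct points $u_1, \ldots, u_d \in \C^\times$. The function
\[ z \mapsto \int_0^z u^{c-1} \prod_i (u - u_i)^{a_i - 1}\,du \]
is $z^c$ times a polynomial of degree $S$ with nonzero constant term. It develops a sphere with cone angles $2\pi c$ at zero, $2\pi a_i$ at $u_i$, and $2\pi(c + S)$ at infinity. Build the chain of samosas with the fractional angle $2\pi(c + S)$ in place of $2\pi c$, and join this sphere to it.
\end{proof}

\subsection{Blocks from M\"obius cone surfaces}
The space $\RP^3$ is the bundle of tangent directions of $\CP^1$. Indeed, for a nonzero $z \in \C^2$, all the vectors $v \in T_z\C^2$ with $\det(z, v) = 1$ project to the same tangent vector of $\CP^1$. In the coordinate $w = z_2/z_1$, that tangent vector is $z_1^{-2}\,\partial_w$. Its direction determines $z$ up to a real factor. The identification is $\operatorname{SL}_2\C$-equivariant, and rotating all directions by an angle $\tau$ is the projective map $z \mapsto e^{-i\tau/2} z$.

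The ratio of $z_1^{-2}\,\partial_w$ to the radial vector $w\,\partial_w$ is $1/(z_1 z_2)$. By~\eqref{eq:coordinates}, the point $\Phi(t, x, y)$ is therefore the direction at $w = e^{t + ix}$ that makes an angle $y$ with the radial direction.

We'll also use the following form of the Poincar\'e--Hopf theorem. Identify the interior of $F$ with the complement of the marked points on a cone surface, so that $s_j$ runs clockwise around the $j$th point. Let $u$ be a nowhere-vanishing vector field. Relative to $u$, the tangent to $\partial F$ makes $\chi(F)$ turns in total. Hence,
\begin{equation}\label{eq:hopf}
\sum_j \big(\text{turning angle of $u$ along $s_j$, relative to the radial direction}\big) = -2\pi\chi(F).
\end{equation}

\begin{prop}\label{prop:mobius-block}
Suppose $F$ has positive genus, or at least three of the angles $\theta_1, \ldots, \theta_n > 0$ are fractional. Then, for any $\ell \neq 0$ and any $y_1, \ldots, y_n$ giving zero excess, there's a block over $F$ with these cone angles, this fiber length, and these twists.
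\end{prop}
\begin{proof}
Use Lemma~\ref{lem:samosas} to identify the interior $F^\circ$ of $F$ with the smooth part of a M\"obius cone surface with the given angles. Let $D$ be its developing map. Choose a nowhere-vanishing vector field $u$ and a closed real 1-form $\omega$ on $F^\circ$, and let $H$ be a primitive of $\omega$ on the universal cover.

Send $(p, \tau) \in \widetilde{F}^\circ \times \R$ to the direction of $dD_p(u)$, rotated by the angle $\ell\tau + H(p)$. This is a local diffeomorphism into $\RP^3$. A deck transformation of $F^\circ \times \R/\Z$ changes it by a M\"obius transformation and a constant rotation of directions, both of which are projective. It's thus the developing map of a projective structure.

Near the $j$th cone point, we can take $D = \zeta^{\theta_j/2\pi}$. Let $\upsilon$ be a continuous determination of the angle from the radial direction to $u$. On the universal cover of the end, the functions
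\[ t + ix = \frac{\theta_j}{2\pi} \log \zeta, \qquad\qquad y = \ell\tau + H + \upsilon \]
are global coordinates onto a half-space $\{t < t_0\}$, and the developing map is $\Phi(t, x, y)$. Deck transformations act by translating $(x, y)$, so the end is conical. The periods are $\Pi(f) = (0, \ell)$ and
\[ \Pi(s_j) = \Big( {-\theta_j},\; \int_{s_j} \omega + \int_{s_j} d\upsilon \Big). \]
The numbers $\int_{s_j} \omega$ can be chosen freely, as long as they sum to zero. By~\eqref{eq:hopf}, we can get any twists that sum to $-2\pi\chi(F)$.
\end{proof}

\subsection{Blocks from hyperbolic cone surfaces}
To get nonzero excess, we replace the standard representation on $\C^2$ with the irreducible 4-dimensional representation of $\operatorname{SL}_2\R$. The two families of lines below are the ones behind the Fuchsian examples in~\cite{GW08}. We need to see how they behave over a cone point.

\begin{prop}\label{prop:hyperbolic-block}
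Let $F$ have genus $g \ge 1$ and one boundary curve. Take an angle $\beta > 0$ for which $A = 2\pi(2g - 1) - \beta$ is positive. For each $\kappa \in \{1, -1\}$, there's a block over $F$ with fiber length $2\pi$, cone angle $\beta$, and excess $-2\kappa A$.
\end{prop}
\begin{proof}
We first construct a family of lines parameterized by $\HH$. Use the disk model, and let $R_\phi \in \operatorname{SL}_2\R$ be the one-parameter subgroup that rotates the disk by the angle $\phi$. Under $R_\phi$, the space $V = \operatorname{Sym}^3 \R^2$ splits into two planes, which rotate at speeds $1/2$ and $3/2$. We can therefore identify $V$ with $\C^2$ so that
\begin{equation}\label{eq:weights}
R_\phi(z_1, z_2) = \big( e^{i(\kappa - 1/2)\phi} z_1,\; e^{i(\kappa + 1/2)\phi} z_2 \big).
\end{equation}
Let $L_0 = \C \times 0$. For $p = G \cdot 0$, with $G \in \operatorname{SL}_2\R$, let $L_p = G L_0$. The projectivizations of the planes $L_p$ form an oriented circle bundle $\mathcal{L} \to \HH$, which comes with a $\operatorname{PSL}_2\R$-equivariant map to $\RP^3$.

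For $p$ near zero, $L_p$ is the graph of a real-linear map $z_2 = B_p(z_1)$. The part of $B_p(z)$ that has first order in $p$ is a complex linear combination of $pz$, $\bar{p}z$, $p\bar{z}$, and $\bar{p}\bar{z}$. Under $R_\phi$, these monomials rotate at the speeds
\[ \kappa + \tfrac12, \qquad \kappa - \tfrac32, \qquad \tfrac32 - \kappa, \qquad -\tfrac12 - \kappa. \]
Only the first matches the speed of $z_2$, so only $pz$ can appear. Its coefficient is nonzero, because otherwise $L_0$ would be invariant under the whole Lie algebra, and $V$ is irreducible. After multiplying the coordinate $z_2$ by a complex constant, we have
\begin{equation}\label{eq:graph}
B_p(z) = pz + O(|p|^2)\,|z|.
\end{equation}
It follows that $\mathcal{L} \to \RP^3$ is a local diffeomorphism along the fiber over zero. By equivariance, it's a local diffeomorphism everywhere.

Now use Theorem~\ref{thm:cone-metrics} to identify $F^\circ$ with the smooth part of a hyperbolic surface with one cone point of angle $\beta$. Pull $\mathcal{L}$ back along the developing map, and divide by $\pi_1 F$. We get an oriented circle bundle over $F^\circ$ with a projective structure.

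Let's check that the end is conical. On its universal cover, we have coordinates $(r, \phi, \psi) \in (0, r_0) \times \R^2$ in which the developing map is
\[ R_\phi \big[ e^{-i\psi/2} : B_r(e^{-i\psi/2}) \big]. \]
The deck group is generated by $f \colon \psi \mapsto \psi + 2\pi$ and $s^0 \colon \phi \mapsto \phi - \beta$. By~\eqref{eq:coordinates}, \eqref{eq:weights}, and~\eqref{eq:graph}, the developing map lifts through $\Phi$ to
\[ (t, x, y) = (\log r,\; \phi,\; \psi - 2\kappa\phi) + r\,\Theta(r, \psi), \]
where $\Theta$ is smooth up to $r = 0$ and $2\pi$-periodic in $\psi$. When $r_0$ is small, this is a uniformly $\mathcal{C}^1$-small perturbation of a linear isomorphism in the variables $(\log r, \phi, \psi)$, which range over a half-space. It's therefore injective, and its image contains a half-space $\{t < t_0\}$. Since $t - \log r$ is bounded, the end is conical, with
\[ \Pi(f) = (0, 2\pi), \qquad\qquad \Pi(s^0) = (-\beta,\; 2\kappa\beta). \]

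Finally, we compare $s^0$ with the boundary of a global section. Identify the unit tangent bundle of $\HH$ with $\operatorname{PSL}_2\R$, and map it equivariantly to $\mathcal{L}$ by $G \mapsto (G \cdot 0,\, G[1 : 0])$. By~\eqref{eq:weights}, this map has degree $1 - 2\kappa$ on each fiber. It turns vector fields into sections of our circle bundle. The radial field near the cone point is $R_\phi$-invariant, so its section runs along the class $s^0$. A nowhere-vanishing field on $F^\circ$ gives a global section, which trivializes the bundle. By~\eqref{eq:hopf}, the boundary of this section is
\[ s = s^0 - (1 - 2\kappa)\,\chi(F)\,f. \]
Its twist is $2\kappa\beta - 2\pi(1 - 2\kappa)\chi(F)$, so the excess is $2\kappa\big(\beta + 2\pi\chi(F)\big) = -2\kappa A$.
\end{proof}

\subsection{Tuning the excess}
We can now join a block of each kind at a cone point. As in a samosa assembly, the angle $\beta$ at the junction disappears from the finished object, but it lets us vary the area of the hyperbolic part continuously.

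\begin{prop}\label{prop:tuning}
Let $F$ have genus $g \ge 2$. For $\ell = \pm 2\pi$, any cone angles $\theta_1, \ldots, \theta_n > 0$, and any twists $y_1, \ldots, y_n$ whose excess satisfies
\[ |E| < 4\pi(2g - 3), \]
there's a block over $F$ with these parameters.
\end{prop}
\begin{proof}
Proposition~\ref{prop:mobius-block} handles $E = 0$, so suppose $E \neq 0$. Cut $F$ along a curve into a surface $F'$ of genus $g - 1$, bounded only by that curve, and a surface $F''$ of genus one. Call the two copies of the curve $s'$ and $s''$. Set
\[ \beta = 2\pi(2g - 3) - |E|/2 > 0. \]
Proposition~\ref{prop:hyperbolic-block} gives a block over $F'$ with cone angle $\beta$ and excess $E$. Reversing the fiber if necessary, we can make its fiber length $\ell$. Its twist is $y' = E - 2\pi\chi(F')$.

Over $F''$, prescribe the given angles and twists at $s_1, \ldots, s_n$, and prescribe the angle $\beta$ and the twist $-y'$ at $s''$. Since $\chi(F) = \chi(F') + \chi(F'')$, these data have zero excess. Proposition~\ref{prop:mobius-block} realizes them with fiber length $\ell$.

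To recover $F \times S^1$, we must glue $s''$ to $-s'$ and $f$ to $f$. The periods of $s''$ and $-s'$ are $(-\beta, -y')$ and $(\beta, -y')$, so the two period maps differ by the mirror. Lemma~\ref{lem:gluing} finishes the proof.
\end{proof}

\section{Assembling graph manifolds}\label{sec:assembling}
\subsection{Matching cone angles with fiber lengths}
We return to the notation of Section~\ref{sec:graph-review}.

\begin{thm}\label{thm:criterion}
Let $M$ be an oriented graph manifold with a splitting. Suppose there are signs $\varepsilon_v = \pm 1$, opposite on the two sides of each torus, such that every piece satisfies condition~\textup{(a)} or condition~\textup{(b)} of Theorem~\ref{intro:criterion}. Then $M$ is projective.
\end{thm}
\begin{proof}
For each piece, pick a condition that it satisfies, and set
\[ \ell_v = \begin{cases} 2\pi\chi_v/k_v & \text{in case (a)} \\ -2\pi\varepsilon_v & \text{in case (b).} \end{cases} \]
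Since $\chi_v < 0$, the sign of $\ell_v$ is $-\varepsilon_v$ in both cases. Neighboring pieces thus have fiber lengths of opposite signs.

We want a block over $F_v$ with fiber length $\ell_v$ and the following cone angles and twists:
\begin{align*}
\theta_j & = \frac{|\ell_w|}{p_j}, & y_j & = -\frac{q_j \ell_v}{p_j} & & \text{at a torus shared with $M_w$,} \\
\theta_j & = \frac{2\pi}{p_j}, & y_j & = \frac{2\pi - q_j \ell_v}{p_j} & & \text{at an exceptional fiber.}
\end{align*}
By~\eqref{eq:charge}, the excess of these data is
\[ E_v = 2\pi\chi_v - \ell_v k_v. \]
In case~(a), the excess vanishes. Each exceptional fiber contributes a fractional angle, so Proposition~\ref{prop:mobius-block} provides the block. In case~(b), we have $g_v > 2$ and
\[ |E_v| \le 2\pi\big(2g_v - 2 + n_v + |k_v|\big) < 4\pi(2g_v - 3), \]
so Proposition~\ref{prop:tuning} provides the block.

At an exceptional fiber, the meridian $m_j = p_j s_j + q_j f_v$ has period $(-2\pi, 2\pi)$. Using Lemma~\ref{lem:filling}, we extend the structure over the whole interior of $M_v$.

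Now consider a torus shared by $M_v$ and $M_w$, and let $\Pi_v$ and $\Pi_w$ be the period maps from its two sides. We've arranged that
\begin{align*}
\Pi_v(f_v) & = (0, \ell_v), & \Pi_v(f_w) & = (\pm\ell_w, 0), \\
\Pi_w(f_v) & = (\pm\ell_v, 0), & \Pi_w(f_w) & = (0, \ell_w),
\end{align*}
where the two signs aren't necessarily the same. The linear map $\sigma = \Pi_w \circ \Pi_v^{-1}$ therefore exchanges the coordinate axes isometrically.

With respect to the boundary orientation from $M_v$, the determinant of $\Pi_v$ is
\[ \det\big(\Pi_v(s_j),\, \Pi_v(f_v)\big) = -\theta_j \ell_v. \]
The same formula holds for $M_w$, which induces the opposite orientation on the torus. Hence, $\det \sigma$ has the sign of $-\ell_v \ell_w$, which is positive. That makes $\sigma$ a quarter turn. Applying Lemma~\ref{lem:gluing} at each torus of the splitting, we get a projective structure on $M$.
\end{proof}

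\begin{cor}\label{cor:homology}
Infinitely many non-geometric graph manifolds are both projective and integer homology spheres.
\end{cor}
\begin{proof}
For $i \in \{1, 2\}$, take a Brieskorn homology sphere with three exceptional fibers, and let $M_i$ be the exterior of a regular fiber. In terms of the standard meridian and longitude, the fiber on $\partial M_i$ is $f_i = d_i \mu_i + \lambda_i$, where $|d_i|$ is the product of the three multiplicities. Orient the two spheres so that $d_1 > 0 > d_2$. Gluing $\mu_1$ to $\lambda_2$ and $\lambda_1$ to $\mu_2$ gives an integer homology sphere. The fibers have intersection number $\pm(d_1 d_2 - 1) \neq 0$, so $M_1$ and $M_2$ are its JSJ pieces.

By~\eqref{eq:charge}, the class $m_j/p_j - k_1 f_1$ on $\partial M_1$ vanishes in $H_1(M_1; \Q)$, so it's a multiple of $\lambda_1$. Comparing with
\[ f_2 = \mu_1 + d_2 \lambda_1 = \frac{1}{d_1} f_1 + \frac{d_1 d_2 - 1}{d_1} \lambda_1, \]
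and arguing symmetrically for $M_2$, we find that $k_i = \pm 1/\big(d_i(d_1 d_2 - 1)\big)$, with the same sign $\pm$ for both pieces. The charges thus have opposite signs, and both pieces satisfy condition~(a). Different multiplicities give different JSJ pieces, so we get infinitely many manifolds.
\end{proof}

\subsection{Finding a suitable cover}
A standard kind of cover increases the genus of every piece without changing anything else in condition~(b).

\begin{prop}\label{prop:cover}
Every non-geometric graph manifold has a finite cover with a splitting whose dual graph is bipartite and whose pieces all satisfy $|k_v| + n_v < 2g_v - 4$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:product-cover}, we can start from a split manifold whose pieces are products $F_v \times S^1$ with $g_v \ge 2$. Counting intersections with the tori modulo two defines a double cover, in which each piece lifts to two copies of itself. Passing to a component of this cover makes the dual graph bipartite.

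Let $d$ be an odd positive integer. For a piece with genus $g$ and $n$ boundary tori, write
\[ \pi_1 F_v = \big\langle a_1, b_1, \ldots, a_g, b_g, s_1, \ldots, s_n \;\big|\; [a_1, b_1] \cdots [a_g, b_g]\,s_1 \cdots s_n \big\rangle. \]
Choose $r \in \Z/d$ with $2r = n$. Let each $s_j$ act on $\Z/d$ by adding $1$, let $a_1$ act by negation, let $b_1$ act by adding $r$, and let the other generators act trivially. The commutator $a_1 b_1 a_1^{-1} b_1^{-1}$ subtracts $2r$, so the relation holds. This action defines a connected $d$-fold cover $F'_v \to F_v$ in which each $s_j$ has a connected preimage $s'_j$.

Take the product of this cover with the $d$-fold cover of $S^1$, and call the new fiber $f'_v$. Over each boundary torus $T$, we see the connected cover given by the subgroup $d\,H_1(T; \Z)$. This subgroup is characteristic, so the gluing maps lift, and the new pieces assemble into a $d^2$-fold cover with the same dual graph.

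The class $d\,m_j$ lifts to $p_j s'_j + q_j f'_v$, so the charges don't change. The numbers $n_v$ don't change either. On the other hand, $\chi(F'_v) = d\,\chi(F_v)$, so the genus of every piece goes to infinity with $d$.
\end{proof}

\begin{cor}\label{cor:virtual}
Every graph manifold has a projective finite cover.
\end{cor}
\begin{proof}
For a geometric manifold, Theorem~\ref{thm:models} gives a projective cover of degree at most two. For a non-geometric one, take the cover from Proposition~\ref{prop:cover}. Its dual graph is bipartite, so we can choose alternating signs and apply Theorem~\ref{thm:criterion}.
\end{proof}

\section{Completing the orientable geometric case}\label{sec:geometric}
\subsection{Overview}
Among closed, orientable, geometric manifolds, Theorem~\ref{thm:models} leaves only one family undecided: the manifolds modeled on $\HH \times \R$ whose base orbifolds are non-orientable. Their bases can be too small to hold the blocks of Section~\ref{sec:blocks}, so we'll construct a family of lines over the whole base at once. The equations we solve are the self-duality equations for certain maximal $\operatorname{Sp}_4\R$ Higgs bundles, as in~\cite{CTT}. We treat them directly, which makes it easy to keep track of exceptional fibers and orientation-reversing symmetries.

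Let $M = \Gamma \backslash (\HH \times \R)$ be closed and orientable. The group $\Gamma$ projects onto a cocompact discrete group $\overline{\Gamma}$ of isometries of $\HH$, with kernel generated by a translation of $\R$~\cite{Sco}. Scale $\R$ so that this translation has length one. Each $\gamma \in \Gamma$ acts by
\[ (p, \tau) \mapsto (\gamma p,\; \epsilon_\gamma \tau + c_\gamma), \]
where $\epsilon_\gamma$ is $1$ if $\gamma$ is holomorphic on $\HH$, and $-1$ if it's antiholomorphic.

We can assume that every $c_\gamma$ is rational. Indeed, let $c'_\gamma$ be the image of $c_\gamma$ under a fixed $\Q$-linear projection $\R \to \Q$. The cocycle $c' - c$ descends to $\overline{\Gamma}$. Since $\overline{\Gamma}$ acts properly, a partition of unity gives a smooth function $U$ with $U(\gamma p) = \epsilon_\gamma U(p) + c'_\gamma - c_\gamma$. Using $\tau + U(p)$ as the second coordinate replaces $c$ with $c'$.

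\subsection{An equivariant holomorphic form}
\begin{lem}\label{lem:form}
There's an integer $N \neq 0$ and a nonzero holomorphic 1-form $\mu$ on $\HH$ such that, with $\nu_\gamma = e^{i\pi N c_\gamma}$,
\[ \gamma^*\mu = \begin{cases} \nu_\gamma^2\,\mu & \text{if } \epsilon_\gamma = 1 \\ \nu_\gamma^2\,\bar{\mu} & \text{if } \epsilon_\gamma = -1. \end{cases} \]
\end{lem}
\begin{proof}
For each $N$, the maps $z \mapsto \nu_\gamma^2 z$ (when $\epsilon_\gamma = 1$) and $z \mapsto \nu_\gamma^2 \bar{z}$ (when $\epsilon_\gamma = -1$) define a representation $\rho$ of $\Gamma$ on $\C$. We're looking for a nonzero fixed vector of the action $\mu \mapsto \rho(\gamma)^{-1} \circ \gamma^*\mu$ on holomorphic forms. Let $\Gamma^+$ be the subgroup where $\epsilon_\gamma = 1$. The forms fixed by $\Gamma^+$ make up a complex vector space, on which any other element acts as an antilinear involution. It's therefore enough to find a nonzero form fixed by $\Gamma^+$.

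If the Riemann surface $\Gamma^+ \backslash \HH$ has positive genus, let $N$ be a common denominator of the numbers $c_\gamma$, which exists because $\Gamma$ is finitely generated. Then we can pull back any nonzero holomorphic form from $\Gamma^+ \backslash \HH$.

Otherwise, $\Gamma^+ \backslash \HH$ is a Riemann sphere with $n \ge 3$ orbifold points $u_1, \ldots, u_n \in \C$, of orders $p_1, \ldots, p_n$. Lift the counterclockwise loop around $u_j$ to an element $\gamma \in \Gamma^+$, and let $c_j$ be the fractional part of $c_\gamma$. Then $p_j c_j$ and $\sum_j c_j$ are integers, and $c_j \neq 0$ because $\Gamma$ acts freely. The multivalued forms
\[ \prod_j (u - u_j)^{c_j - 1}\,du \qquad\text{and}\qquad \prod_j (u - u_j)^{-c_j}\,du \]
have the required monodromy for $N = 1$ and $N = -1$, respectively. Their lifts to $\HH$ are holomorphic over the orbifold points, because $p_j c_j$ and $p_j(1 - c_j)$ are positive integers. Their orders at infinity are integers with sum $n - 4 \ge -1$, so one of them is holomorphic there too.
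\end{proof}

\subsection{A flat connection}
In the upper half-plane model, let $\eta_0 = dz/\operatorname{Im} z$ and $\varpi = \operatorname{Re} \eta_0$. Writing $dA$ for the hyperbolic area form, we have
\[ d\eta_0 + i\varpi \wedge \eta_0 = 0, \qquad d\varpi = dA, \qquad \eta_0 \wedge \bar{\eta}_0 = -2i\,dA. \]
The function $h = |\mu/\eta_0|^2$ is smooth and $\overline{\Gamma}$-invariant. We use the Laplacian defined by $d{*}da = \Delta a\,dA$.

\begin{lem}\label{lem:toda}
There are smooth, $\overline{\Gamma}$-invariant real functions $a$ and $b$ on $\HH$ with
\begin{equation}\label{eq:toda}
\Delta a = 2h e^{4a} - 2e^{2b - 2a}, \qquad\qquad \Delta b = 2e^{2b - 2a} - 1.
\end{equation}
\end{lem}
\begin{proof}
Choose a finite-index normal subgroup of $\overline{\Gamma}$ that uniformizes a closed Riemann surface $X$. The system~\eqref{eq:toda} consists of the Euler--Lagrange equations of
\[ I(a, b) = \int_X \Big( \tfrac12 |da|^2 + \tfrac12 |db|^2 + e^{2b - 2a} + \tfrac12 h e^{4a} - b \Big)\,dA. \]
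By Trudinger's inequality, $I$ is finite and differentiable on pairs of $W^{1,2}$ functions. It's also strictly convex. Let $a_0$ and $b_0$ be the means of $a$ and $b$. Since $\log h$ is integrable, Jensen's inequality gives a constant $C > 0$ with
\[ I(a, b) \ge \tfrac12 \|da\|^2 + \tfrac12 \|db\|^2 + \operatorname{Area}(X) \Big( e^{2(b_0 - a_0)} - (b_0 - a_0) + C e^{4a_0} - a_0 \Big). \]
Together with the Poincar\'e inequality, this shows that $I$ is coercive, so it has a unique minimizer. The right-hand sides of~\eqref{eq:toda} lie in every $L^p$ space with $p < \infty$, so elliptic regularity makes the minimizer smooth. Uniqueness makes it $\overline{\Gamma}$-invariant.
\end{proof}

\begin{thm}\label{thm:product}
Every closed, orientable manifold modeled on $\HH \times \R$ is projective.
\end{thm}
\begin{proof}
Using Lemmas~\ref{lem:form} and~\ref{lem:toda}, define two $(1,0)$-forms and two real 1-forms on $\HH$:
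\[ \eta = e^{b - a}\eta_0, \qquad \xi = e^{2a}\mu, \qquad \alpha_1 = {*}da, \qquad \alpha_2 = \varpi + {*}db. \]
Since $da + i\,{*}da$ and $db + i\,{*}db$ have type $(1,0)$, these forms satisfy
\begin{equation}\label{eq:first-order}
d\eta + i(\alpha_2 - \alpha_1) \wedge \eta = 0, \qquad d\xi + 2i\alpha_1 \wedge \xi = 0, \qquad \eta \wedge \xi = 0.
\end{equation}
Give the trivial bundle $\HH \times \C^2$ the real-linear connection
\[ \nabla(z_1, z_2) = \big( dz_1 + i\alpha_1 z_1 + \xi\bar{z}_1 + \bar{\eta} z_2,\;\; dz_2 + i\alpha_2 z_2 + \eta z_1 \big). \]
By~\eqref{eq:first-order}, the off-diagonal and antilinear terms of the curvature vanish. The remaining terms are the diagonal entries
\[ i\,d\alpha_1 + \xi \wedge \bar{\xi} - \eta \wedge \bar{\eta} \qquad\text{and}\qquad i\,d\alpha_2 + \eta \wedge \bar{\eta}, \]
which vanish by~\eqref{eq:toda}. The connection is thus flat.

Next, we lift the action of $\Gamma$. If $\epsilon_\gamma = 1$, then $\gamma^*\eta_0 = e^{i\phi}\eta_0$ and $\gamma^*\varpi = \varpi - d\phi$ for some real function $\phi$. Lift $\gamma$ to
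\[ (p, z_1, z_2) \mapsto \big(\gamma p,\; \nu_\gamma z_1,\; \nu_\gamma e^{i\phi} z_2\big). \]
If $\epsilon_\gamma = -1$, then $\gamma^*\eta_0 = e^{i\phi}\bar{\eta}_0$ and $\gamma^*\varpi = -\varpi - d\phi$, and $\gamma$ changes the signs of ${*}da$ and ${*}db$. Lift $\gamma$ to
\[ (p, z_1, z_2) \mapsto \big(\gamma p,\; \nu_\gamma \bar{z}_1,\; \nu_\gamma e^{i\phi} \bar{z}_2\big). \]
By Lemma~\ref{lem:form}, substituting the lift into the formula for $\nabla$ multiplies its two components by $\nu_\gamma$ and $\nu_\gamma e^{i\phi}$, after conjugating them in the second case. In other words, the lifts preserve $\nabla$. In a parallel trivialization, they act by constant elements of $\operatorname{GL}_4\R$.

Pull the flat bundle back to $\HH \times \R$, and consider the section $Z = (e^{i\pi N\tau}, 0)$. By the definition of $\nu_\gamma$, it's invariant under the lifts. In a parallel trivialization, it therefore defines an equivariant map $[Z] \colon \HH \times \R \to \RP^3$. Suppose a tangent vector $v$ is in the kernel of the derivative, so $\nabla_v Z \in \R Z$. The second component of $\nabla_v Z$ is $\eta(v)\,e^{i\pi N\tau}$, so $v$ must be tangent to the $\R$ factor. Then $\nabla_v Z = i\pi N\,d\tau(v)\,Z$, which forces $v = 0$. Hence, $[Z]$ is the developing map of a projective structure on $M$.
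\end{proof}

\begin{cor}\label{cor:geometric}
The only closed, orientable, geometric 3-manifold that isn't projective is $\RP^3 \# \RP^3$.
\end{cor}
\begin{proof}
The closed, orientable manifolds modeled on $S^2 \times \R$ are $S^2 \times S^1$ and $\RP^3 \# \RP^3$~\cite{Sco}. Theorems~\ref{thm:models} and~\ref{thm:product} therefore cover every case.
\end{proof}

\section{Allowing odd cycles and small genus}\label{sec:questions}
For a split graph manifold, the cover in Proposition~\ref{prop:cover} does two jobs. It creates enough hyperbolic area to compensate for charges that vanish or have the wrong sign, and it removes odd cycles from the dual graph. Our blocks can't avoid the second job. The determinant computation in the proof of Theorem~\ref{thm:criterion} shows that a quarter turn always joins blocks whose fiber lengths have opposite signs. To close up an odd cycle, we'd want a piece whose fiber switches from one axis of the period plane to the other.

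\begin{question}
Is there a projective structure with conical ends on the interior of some $F \times S^1$ in which the period of the fiber lies on the $y$ axis at one end and on the $x$ axis at another?
\end{question}

We know no obstruction in the cases that Theorem~\ref{intro:criterion} leaves out.

\begin{question}
Does every graph manifold admit a real projective structure?
\end{question}

\begin{thebibliography}{GW12}

\bibitem[ADL24]{ADL}
Daniele Alessandrini, Colin Davalo, and Qiongling Li, \emph{Projective structures with (quasi-)Hitchin holonomy}, J. Lond. Math. Soc. (2) \textbf{110} (2024).

\bibitem[BDL18]{BDL}
Samuel Ballas, Jeffrey Danciger, and Gye-Seon Lee, \emph{Convex projective structures on nonhyperbolic three-manifolds}, Geom. Topol. \textbf{22} (2018), 1593--1646.

\bibitem[Bar09]{Bar}
David Baraglia, \emph{$G_2$ geometry and integrable systems}, D.Phil. thesis, University of Oxford, 2009.

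\bibitem[Ben06]{Ben}
Yves Benoist, \emph{Convexes divisibles IV: structure du bord en dimension 3}, Invent. Math. \textbf{164} (2006), 249--278.

\bibitem[BS05]{BS}
Sergei Buyalo and Pavel Svetlov, \emph{Topological and geometric properties of graph-manifolds}, St. Petersburg Math. J. \textbf{16} (2005), 297--340.

\bibitem[CG15]{CG}
Daryl Cooper and William Goldman, \emph{A 3-manifold with no real projective structure}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{24} (2015), 1219--1238.

\bibitem[CTT19]{CTT}
Brian Collier, Nicolas Tholozan, and J\'er\'emy Toulisse, \emph{The geometry of maximal representations of surface groups into $\mathrm{SO}_0(2,n)$}, Duke Math. J. \textbf{168} (2019), 2873--2949.

\bibitem[FaM25]{FaM}
Gianluca Faraco and Arnaud Maret, \emph{On the symplectic geometry of branched hyperbolic surfaces in genus two}, 2025, arXiv:2511.23323.

\bibitem[FeM23]{FM}
Aaron Fenyes and Arnaud Maret, \emph{The geometry of Deroin--Tholozan representations}, 2023, arXiv:2312.09199.

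\bibitem[GW08]{GW08}
Olivier Guichard and Anna Wienhard, \emph{Convex foliated projective structures and the Hitchin component for $\mathrm{PSL}_4(\R)$}, Duke Math. J. \textbf{144} (2008), 381--445.

\bibitem[GW12]{GW12}
Olivier Guichard and Anna Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. \textbf{190} (2012), 357--438.

\bibitem[Kap93]{Kap93}
Michael Kapovich, \emph{Flat conformal structures on 3-manifolds, I: Uniformization of closed Seifert manifolds}, J. Differential Geom. \textbf{38} (1993), 191--215.

\bibitem[Kap08]{Kap08}
Michael Kapovich, \emph{Kleinian groups in higher dimensions}, Geometry and dynamics of groups and spaces, Progr. Math., vol.~265, Birkh\"auser, 2008.

\bibitem[Kat85]{Kat}
Masahide Kato, \emph{On compact complex 3-folds with lines}, Japan. J. Math. (N.S.) \textbf{11} (1985), 1--58.

\bibitem[KL98]{KL}
Michael Kapovich and Bernhard Leeb, \emph{3-manifold groups and nonpositive curvature}, Geom. Funct. Anal. \textbf{8} (1998), 841--852.

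\bibitem[Luo95]{Luo}
Feng Luo, \emph{M\"obius structures on Seifert manifolds, I}, J. Differential Geom. \textbf{42} (1995), 634--664.

\bibitem[McO88]{McO}
Robert McOwen, \emph{Point singularities and conformal metrics on Riemann surfaces}, Proc. Amer. Math. Soc. \textbf{103} (1988), 222--224.

\bibitem[Mol97]{Mol}
Emil Moln\'ar, \emph{The projective interpretation of the eight 3-dimensional homogeneous geometries}, Beitr\"age Algebra Geom. \textbf{38} (1997), 261--288.

\bibitem[MP19]{MP}
Gabriele Mondello and Dmitri Panov, \emph{Spherical surfaces with conical points: systole inequality and moduli spaces with many connected components}, Geom. Funct. Anal. \textbf{29} (2019), 1110--1193.

\bibitem[Nor86]{Nor}
Madhav Nori, \emph{The Schottky groups in higher dimensions}, The Lefschetz centennial conference, Part I, Contemp. Math., vol.~58, Amer. Math. Soc., 1986, 195--197.

\bibitem[Sco83]{Sco}
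Peter Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. \textbf{15} (1983), 401--487.

\bibitem[Thi97]{Thi}
B.~Thiel, \emph{Einheitliche Beschreibung der acht Thurstonschen Geometrien}, Diplomarbeit, Universit\"at G\"ottingen, 1997.

\bibitem[Tro91]{Tro}
Marc Troyanov, \emph{Prescribing curvature on compact surfaces with conical singularities}, Trans. Amer. Math. Soc. \textbf{324} (1991), 793--821.

\bibitem[Wal68]{Wal}
Friedhelm Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. (2) \textbf{87} (1968), 56--88.

\end{thebibliography}

\end{document}
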